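\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fail}{fail}
\DeclareMathOperator{\Aut}{Aut}

\title[Factorisations of symmetric hypergraphs]{The existence of designs without absorbers:\\ factorisations of symmetric hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

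\begin{abstract}
We prove an exact version of the Pippenger--Spencer theorem for symmetric hypergraphs. Let $H$ be an edge-transitive $D$-regular $k$-uniform hypergraph on $N$ vertices with codegrees at most $D/(\log N)^C$. Suppose that a non-zero multiple of each vertex is a short integer combination of edges. We show that if the linear equations for a perfect matching of $H$ have a solution in integers, then $H$ can be partitioned into perfect matchings. In general, $H$ can be partitioned into regular spanning subhypergraphs of the least degree for which these equations are solvable.

As a special case, for every $r$-uniform hypergraph $F$, the copies of $F$ in a large complete $r$-uniform hypergraph can be partitioned into $F$-designs of the least index permitted by divisibility. The theorem also contains the existence of Steiner systems, of large sets and of subspace designs. The proof constructs no absorbers. It compares the growth of a family of matchable sets with an isoperimetric inequality.
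\end{abstract}

\maketitle

\section{Introduction}

Many existence problems in design theory ask for a perfect matching in a highly symmetric hypergraph. A Steiner system, for example, is a perfect matching in the hypergraph whose vertices are the $r$-subsets of an $n$-set and whose edges list the $r$-subsets of each $f$-set. We show that for a broad class of symmetric hypergraphs, such problems are decided by linear algebra over the integers.

\subsection{Background}
A \emph{$k$-graph} is a $k$-uniform hypergraph. The \emph{codegree} of two distinct vertices is the number of edges containing both. A \emph{$\lambda$-factor} is a set of edges covering every vertex exactly $\lambda$ times, and a \emph{$1$-factorisation} is a partition of the edges into $1$-factors, that is, perfect matchings. For $r$-graphs $F$ and $G$, an \emph{$(F,\lambda)$-design of $G$} is a set of distinct copies of $F$ covering every edge of $G$ exactly $\lambda$ times. A partition of all copies of $F$ into such designs is called a \emph{large set}.

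The approximate theory is very general. Extending R\"odl's nibble~\cite{Ro}, Pippenger and Spencer~\cite{PS} proved that the edges of any $D$-regular $k$-graph with codegrees $o(D)$ can be partitioned into $(1+o(1))D$ matchings.

Exact results have required much more structure. Baranyai~\cite{Ba} found $1$-factorisations of complete hypergraphs, Wilson~\cite{W75} settled the existence of graph designs, and Teirlinck~\cite{Te} constructed non-trivial designs of every strength. Keevash~\cite{K1} proved the existence conjecture for block designs. Glock, K\"uhn, Lo and Osthus~\cite{GKLO} reproved it by iterative absorption, and obtained $(F,\lambda)$-designs for arbitrary $F$ when $\lambda$ is at most a small multiple of the number of vertices. Keevash~\cite{K2} went on to treat large sets, resolvable designs and partite designs. Shorter proofs of the existence conjecture are given in~\cite{DP,K3}, and Keevash, Sah and Sawhney~\cite{KSS} proved its analogue for subspaces. Each of the proofs in~\cite{DP,GKLO,K1,K2,K3,KSS} builds absorbers suited to its setting. Factorisations of dense hypergraphs and of random Steiner systems are studied in the recent papers~\cite{CGL,Res}.

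The general result closest to ours is due to Kuperberg, Lovett and Peled~\cite{KLP}. They used Fourier analysis to find regular substructures, assuming only symmetry, divisibility and a boundedness condition which follows from `local decodability'. Lovett, Rao and Vardy~\cite{LRV} extended this to large sets. With $N$ independent constraints, the structures obtained in~\cite{KLP} have more than $N^6$ elements, whereas a perfect matching has $N/k$. For sparse systems of full rank, we show that hypotheses of this kind suffice down to the smallest possible size.

\subsection{Factorisations of symmetric hypergraphs}
Let $H$ be a $k$-graph on $V$. We identify $H$ with its edge set, and we identify vertices and sets of vertices with their indicator vectors in $\Z^V$. A \emph{word} is a vector $z\in\Z^H$. Its \emph{length} is $\|z\|_1$ and its \emph{boundary} is $\partial z:=\sum_{e\in H}z_e e$. A \emph{signed $\lambda$-factor} is a word whose boundary equals $\lambda$ at every vertex.

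Suppose that $H$ is $D$-regular with $D\ge1$. The integers $\lambda$ for which a signed $\lambda$-factor exists form a subgroup of $\Z$ containing $D$. Let $\lambda(H)$ be its positive generator. Clearly a $\lambda$-factor can exist only if $\lambda(H)\mid\lambda$.

\begin{defin}
We call $H$ \emph{$M$-symmetric} if every orbit of $\Aut(H)$ on the edges has size at least $|H|/M$. We call $H$ \emph{$M$-decodable} if for every vertex $v$, some non-zero multiple of $v$ is the boundary of a word of length at most $M$.
\end{defin}

Edge-transitive hypergraphs are $1$-symmetric. Decodability is the full rank case of the local decodability of~\cite{KLP}.

\begin{theorem}[Factorisation theorem]\label{thm:main}
For every $k\ge2$ there exists $C$ such that the following holds for all $M$ and all $N\ge N_0(k,M)$. Let $H$ be a non-empty $D$-regular $k$-graph on $N$ vertices with all codegrees at most $D/(\log N)^C$. If $H$ is $M$-symmetric and $M$-decodable, then $H$ can be partitioned into $\lambda(H)$-factors.
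\end{theorem}

Thus for $0\le\lambda\le D$, such an $H$ has a $\lambda$-factor if and only if it has a signed one. Moreover, it has a $1$-factorisation if and only if it has a signed perfect matching. The degree may be as small as a power of $\log N$.

Some codegree condition is needed, as disjoint unions of Petersen graphs show. The symmetry assumption cannot be dropped either. For large odd $D$, take $D$ disjoint graphs of order $D+2$, each with one vertex of degree $D-1$ and all others of degree $D$. Join the deficient vertices to one new vertex. The resulting $D$-regular graph is $O(1)$-decodable and has a signed perfect matching, but it has no perfect matching.

\subsection{Large sets of $F$-designs}
Theorem~\ref{thm:main} applies to designs in any sufficiently symmetric host which contains one moderately large clique.

\begin{theorem}\label{thm:hosts}
For every $r$-graph $F$ on $f>r$ vertices, none of them isolated, there exist $C'$ and $N_0$ such that the following holds. Let $G$ be an $r$-graph with $N\ge N_0$ edges which contains a clique on at least $(\log N)^{C'}$ vertices. Suppose that $\Aut(G)$ is transitive on the edges and on the $f$-vertex cliques of $G$. Let $H$ be the hypergraph on $E(G)$ whose edges are the copies of $F$ lying in $f$-vertex cliques. Then $H$ can be partitioned into $(F,\lambda(H))$-designs of $G$.
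\end{theorem}

Examples of such $G$ include the Kneser graphs on the $t$-subsets of an $n$-set with $t\le n^{c}$, for a suitable $c=c(F)>0$.

For complete hosts the value of $\lambda(H)$ is known. Let $g_i$ be the greatest common divisor of the degrees of the $i$-sets in $F$. The complete $r$-graph $K^{(r)}_n$ is \emph{$(F,\lambda)$-divisible} if $g_i\mid\lambda\binom{n-i}{r-i}$ for all $0\le i<r$.

\begin{cor}[Large sets of $F$-designs]\label{cor:F}
Let $F$ be as in Theorem~\ref{thm:hosts} and let $n$ be sufficiently large. Let $\lambda_0$ be the least positive integer for which $K_n^{(r)}$ is $(F,\lambda_0)$-divisible. Then the copies of $F$ in $K_n^{(r)}$ can be partitioned into $(F,\lambda_0)$-designs.
\end{cor}

Taking unions gives an $(F,\lambda)$-design for every $\lambda$ allowed by divisibility, up to the number of copies of $F$ through an edge. For complete hosts this strengthens the main theorem of~\cite{GKLO}. When $F$ is a clique it gives new proofs of the existence of block designs~\cite{K1} and of large sets~\cite{K2}.

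\subsection{Designs in finite geometries}
No further combinatorial work is needed to pass to other geometries. Here is an illustration.

\begin{cor}\label{cor:geom}
Fix a prime power $q$ and $f>r\ge1$, and let $n$ be sufficiently large. Let $X$ consist of the subspaces of $\mathbb F_q^n$, or of the totally isotropic subspaces of a classical polar space of rank $n$ over $\mathbb F_q$. Let $H$ be the hypergraph on the $r$-dimensional members of $X$ whose edges list the $r$-subspaces of each $f$-dimensional member. Then $H$ can be partitioned into $\lambda(H)$-factors.
\end{cor}

For $\mathbb F_q^n$, Ray-Chaudhuri and Singhi~\cite{RS} showed that signed designs exist under the usual divisibility conditions, so we recover the existence of subspace designs~\cite{KSS}. In polar spaces, designs of large index were obtained by Wei{\ss}~\cite{We} using~\cite{KLP}.

\subsection{Outline of the paper}
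After fixing notation in Section~\ref{sec:not}, we sketch the argument in Section~\ref{sec:sketch}. Section~\ref{sec:tools} collects tools, and Section~\ref{sec:res} introduces the random structure on which the proof is based. The two main estimates are proved in Sections~\ref{sec:cost} and~\ref{sec:iso}. We deduce the results above in Section~\ref{sec:proofs}.

Theorem~\ref{thm:main} does not cover the quasirandom and minimum degree results of~\cite{GKLO}, where there is no symmetry. Nor does it cover partite hypergraphs, which are not decodable.

\section{Notation}\label{sec:not}

From now on we fix $k,M\ge2$ and a $k$-graph $H$ on $V$ as in Theorem~\ref{thm:main}, with $N$ large and $C:=120k^2(2k^2+2k+3)$. Put
\[
\ell:=\log N,\qquad \gamma:=\ell^{-2k(k+1)-3},\qquad \delta:=\ell^{-C}=\gamma^{120k^2},\qquad m:=M!.
\]
Note that $1/\delta\le D\le N^{k-1}$. Implicit constants depend only on $k$ and $M$. A word is \emph{short} if its length is $O(1)$. By decodability, $mv$ is the boundary of a short word for each $v\in V$. In particular, $\lambda:=\lambda(H)$ divides $m$.

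A quantity is \emph{negligible} if it is $N^{-\omega(1)}$. An event holds \emph{with very high probability (wvhp)} if its complement has negligible probability. All such estimates will be uniform, so we take union bounds over $N^{O(1)}$ events without comment. We write $a=b\pm c$ if $|a-b|\le c$.

\section{Outline of the methods}\label{sec:sketch}

As in the treatment of large sets in~\cite{K2}, we encode a factorisation of $H$ as a perfect matching of an auxiliary hypergraph $J$ on a set $U$. Call a subset of $U$ \emph{matchable} if it is a disjoint union of edges of $J$, and \emph{divisible} if it is an integer combination of edges. We will find a matchable set with matchable complement.

\subsection{Reservoirs}
Let $T\subseteq U$ be uniformly random. We choose a sparse random `reservoir', on which $T$ may be altered in prescribed ways. Let $\cC$ be the family of divisible sets obtainable in this way, and let $\cR\subseteq\cC$ consist of the matchable ones. The aim is to show that $\cR$ makes up more than half of $\cC$. The same then holds for $U\sm T$, and we are done by the pigeonhole principle.

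We measure progress by $\Delta$, the logarithm of the ratio of the (weighted) sizes of $\cC$ and $\cR$. The nibble, followed by a greedy cover of its leftover as in~\cite{GKLO}, shows that $\cR$ is non-empty. So $\Delta$ is at most polynomial in $N$.

\subsection{Growth}
Adding a disjoint edge to $T$ leaves $\cC$ unchanged and can only enlarge $\cR$. Suppose that $\Delta$ decreases slowly as random edges are added. Then a typical edge hardly changes $\cR$. Since the distribution of $T$ is insensitive to local changes, \emph{removing} a typical edge hardly changes $\cR$ either. Hence $\cR$ is almost closed under short integer combinations of edges, whatever their signs. This observation takes the place of absorbers.

\subsection{Isoperimetry}
The family $\cC$ is the image of a product space with only $O(\gamma|U|)$ coordinates, and each coordinate acts by short words. A non-empty family which is almost closed under all coordinate changes is almost everything. There are far fewer coordinates than edges that we can add, so this forces $\Delta$ to decay at a fast exponential rate.

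The dichotomy between growth and invariance goes back to work on random subset sums~\cite{ER}. Combining a derivative formula with an isoperimetric inequality is familiar from sharp thresholds~\cite{Ta}. We also use the rest of an edge through $u$ as a substitute for $-u$, as is done by the extension operator of~\cite{GKLO} and the anti-edges of~\cite{DP}.

\section{Tools}\label{sec:tools}

\subsection{The auxiliary hypergraph}
A \emph{slot} is a triple $(v,c,i)\in V\times[D/\lambda]\times[\lambda]$. We call $v$ its \emph{class} and $c$ its \emph{colour}. Each class has $D$ slots. Let $U$ consist of the slots and the edges of $H$. Let $J$ be the $(k+1)$-graph on $U$ with an edge
\[
\{e\}\cup\{(v,c,i(v)):v\in e\}
\]
for every $e\in H$, every colour $c$ and every function $i\colon e\to[\lambda]$. A perfect matching of $J$ gives a partition of $H$ into $\lambda$-factors. The hypergraph $J$ is regular of degree $d:=\lambda^{k-1}D$, its codegrees are at most $\delta d$, and $|U|=\Theta(ND)$.

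Let $\mathfrak G$ be the group generated by $\Aut(H)$, the permutations of the colours, and the permutations of the $\lambda$ slots with a given class and colour. It acts on $J$ and permutes the classes. Each of its orbits on the edges of $J$ has size at least $|J|/M$.

Unless we say otherwise, edges and words now refer to $J$. A \emph{petal} at $u\in U$ is a set $f\sm\{u\}$ with $u\in f\in J$. There are $d$ petals at $u$, and greedily one finds at least $1/(k\delta)$ disjoint ones.

Let $\Lambda\subseteq\Z^U$ be the lattice generated by the edges. Define a linear map $\varphi\colon\Z^U\to\Z^V$ by sending each slot to its class and each $e\in H$ to $-\sum_{v\in e}v$. Then $\varphi$ vanishes on $\Lambda$.

\begin{lemma}\label{lem:lattice}
The following hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item $U\in\Lambda$.
\item If $y\in\Z^U$ and $\varphi(y)=0$, then $my$ is the boundary of a word of length $O(\|y\|_1)$.
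\item There are a set $B\subseteq U$, a linear map $\rho\colon\Z^U\to\Z^B$ and a set $Q$ of $O(\gamma|U|)$ edges with the following properties. For each $u\in U$, either $\rho(u)=u$ or $-\rho(u)$ is a petal at $u$. Moreover, $\rho(Q)$ generates $\rho(\Lambda)$ modulo $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in\Z^V$ put $y^c:=\sum_vy_v(v,c,1)$. A word $z$ of $H$ and a colour $c$ give a word of $J$ of the same length with boundary $z+(\partial z)^c$. Also, $(v,c,i)-(v,c,1)$ is a difference of two edges.

For (i), let $z$ be a signed $\lambda$-factor of $H$. Use $z$ in every colour but the last, and use $H-(D/\lambda-1)z$ in the last. The latter is also a signed $\lambda$-factor. The total boundary is $H+\lambda\sum_cV^c$, which is congruent to $U$ modulo $\Lambda$.

For (ii), it suffices to show that $mu-m\varphi(u)^1$ is the boundary of a short word for each $u\in U$. If $u\in H$, then $u-\varphi(u)^1$ is an edge. If $u=(v,c,i)$, take a short word of $H$ with boundary $mv$, and subtract its copy in colour $1$ from its copy in colour $c$. This has boundary $m(v,c,1)-m(v,1,1)$, and we can replace $(v,c,1)$ by $u$.

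For (iii), put each vertex into $B$ independently with probability $\gamma$. With positive probability, $|B|\le2\gamma|U|$ and every $u$ has a petal $P_u\subseteq B$. Let $\rho(u):=u$ for $u\in B$ and $\rho(u):=-P_u$ otherwise. Add edges to $Q$ as long as they enlarge the subgroup of $\Z_m^B$ generated by $\rho(Q)$. This happens at most $|B|\log_2m$ times.
\end{proof}

\subsection{Probabilistic tools}
We use Freedman's inequality~\cite{Fr}, and its version for jump processes~\cite[Appendix~B]{SW}.

\begin{lemma}\label{lem:freedman}
Let $X$ be a martingale with $X_0=0$, whose jumps have size at most $a$ and whose predictable quadratic variation is at most $b$. Then $\mathbb P(\sup_t|X_t|\ge s)\le2\exp(-s^2/(2b+as))$.
\end{lemma}

For distinct $u,v\in U$ let $x(u,v)$ be their codegree divided by $d$, and let $x(u,u):=0$. So $x(u,v)\le\delta$ and $\sum_vx(u,v)=k$. A set $S\subseteq U$ is \emph{$\beta$-sparse} if $\sum_{v\in S}x(u,v)\le\beta$ for all $u\in U$. In that case at most $\beta d$ petals at any vertex meet $S$. Exposing one vertex at a time in Lemma~\ref{lem:freedman} gives the following.

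\begin{fact}\label{fact:random}
Let $S$ contain the vertices independently, each with probability at most $p$. Then wvhp $S$ is $(kp+\delta^{1/3})$-sparse. If all the probabilities equal $p$, then wvhp $S$ contains $(p^k\pm\delta^{1/3})d$ petals at every vertex.
\end{fact}

\begin{lemma}\label{lem:petals}
Let $S$ be $\beta$-sparse. Suppose that petals are chosen one at a time, at most $m$ of them at each vertex of $S$. Suppose that each is uniform among at least $\eta d$ options, which may depend on the earlier choices. Then wvhp the union of the chosen petals is $O(\beta/\eta+\delta\ell^2)$-sparse.
\end{lemma}

\begin{proof}
Fix $u$. Each petal adds at most $k\delta$ to the relevant sum. The conditional expectations of these increments total at most $(m/\eta)\sum_vx(u,v)\sum_{h\in S}x(h,v)\le mk\beta/\eta$. Now apply Lemma~\ref{lem:freedman}.
\end{proof}

The next lemma is the subadditivity of entropy~\cite[Chapter~4]{BLM}, applied to an indicator function.

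\begin{lemma}\label{lem:tensor}
Let $A$ be a set of measure $\mu(A)>0$ in a finite product of probability spaces, and choose $y$ from $\mu(\,\cdot\mid A)$. Let $p_i(y)$ be the probability that $y$ stays in $A$ when its $i$th coordinate is resampled. Then $\log(1/\mu(A))\le\sum_i\E\log(1/p_i(y))$.
\end{lemma}

\subsection{The nibble}
The \emph{greedy process on $T\subseteq U$} starts from $S_0:=T$. Each edge contained in the current set $S_t$ is chosen at rate $1/d$, and its vertices are then deleted. The following analysis is standard (cf.~\cite{BB}).

\begin{lemma}\label{lem:nibble}
Let $T\subseteq U$ be uniformly random. Wvhp, $S_{1/\ell}$ contains $(2^{-k}-o(1))d$ petals at every vertex, and $S_t$ is eventually $O(\gamma^{3k})$-sparse.
\end{lemma}

\begin{proof}
Let $p=p(t)$ solve $p'=-p^{k+1}$ with $p(0)=1/2$. Let $t_1\le\gamma^{-3k^2}$ be the time at which $p=\gamma^{3k}$. Let $y_u(t)$ be the proportion of petals at $u$ inside $S_t$, and put $s_u(t):=\sum_{v\in S_t}x(u,v)$ and $\varepsilon(t):=\max_u|y_u(t)-p^k|$.

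All $y_u$ and $s_u$ have jumps $O(\delta)$ and drifts $O(1)$, and they are decreasing. By Lemma~\ref{lem:freedman}, wvhp their martingale parts stay within $\delta^{1/3}$ of zero up to time $t_1$. Also $\varepsilon(0)\le\delta^{1/3}$ wvhp, by Fact~\ref{fact:random}.

A petal $P\subseteq S_t$ is hit at rate $\sum_{v\in P}y_v\pm k^2\delta$. So $y_u$ has drift $-y_u(kp^k\pm(k\varepsilon+k^2\delta))$, while $(p^k)'=-kp^{2k}$. As long as $\varepsilon\le p^k$, this yields
\[
\varepsilon(t)\le3\delta^{1/3}+\int_0^t3kp^k\varepsilon .
\]
Since $\int_0^tp^k=\log(1/(2p(t)))$, Gr\"onwall's inequality gives $\varepsilon(t)\le3\delta^{1/3}p^{-3k}\le\delta^{1/4}$. This is much smaller than $p^k$, so the bound persists up to time $t_1$. The first assertion follows. Finally, $s_u$ has drift $-p^ks_u\pm k\delta^{1/4}$. Hence $s_u(t_1)\le2kp(t_1)+k\delta^{1/4}t_1+2\delta^{1/3}=O(\gamma^{3k})$.
\end{proof}

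\section{Reservoirs}\label{sec:res}

\subsection{Dials and switches}
Reservoirs are made of two kinds of \emph{objects}. Dials will deal with divisibility modulo $m$, and switches with the equations given by $\varphi$.

\begin{defin}
A \emph{dial} consists of a \emph{centre} $u\in U$ and a sequence of $m-1$ disjoint petals at $u$. Its \emph{states} are the pairs $(b,j)\in\{0,1\}\times\{0,\dots,m-1\}$. In state $(b,j)$, the centre is present if and only if $b=1$, and the $i$th petal is present if and only if $i\le j$.

A \emph{switch} consists of a centre, which is a slot, and a sequence of $m$ disjoint petals at it. In its state \emph{on} all the petals are present, and in its state \emph{off} all are absent. A switch does not control its centre.

A \emph{reservoir} $\cA$ is a set of vertex-disjoint objects, and $V(\cA)$ is the union of their centres and petals. A \emph{state} $\sigma$ of $\cA$ assigns a state to each object. For $Y\subseteq U$, we obtain $Y[\sigma]$ from $Y$ by making the controlled vertices present or absent as $\sigma$ prescribes.
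\end{defin}

Let $\Sigma_v$ be the set of switches whose centre has class $v$, and let $\sigma_v$ be the number of these that are on. We give each state the weight
\[
W_\cA(\sigma):=\prod_{v\in V}\binom{|\Sigma_v|}{\sigma_v}^{-1},
\]
and extend $W_\cA$ additively to sets of states. Define
\[
\cC(\cA,Y):=\{\sigma:Y[\sigma]\in\Lambda\},\qquad
\cR(\cA,Y):=\{\sigma:Y[\sigma]\text{ is matchable}\},
\]
\[
\Delta(\cA,Y):=\log\frac{W_\cA(\cC(\cA,Y))}{W_\cA(\cR(\cA,Y))}.
\]
If $\cR(\cA,Y)=\emptyset$, we put $\Delta(\cA,Y):=|U|^2$. Otherwise $0\le\Delta(\cA,Y)=O(|U|)$.

For $Y,Y'\subseteq U$ let
\[
\dist_\cA(Y,Y'):=\frac{W_\cA(\cR(\cA,Y)\mathbin{\triangle}\cR(\cA,Y'))}{W_\cA(\cR(\cA,Y)\cup\cR(\cA,Y'))},
\]
where $0/0:=0$. This satisfies the triangle inequality. Indeed, order the states by independent exponential clocks with rates $W_\cA$. Then $\dist_\cA(Y,Y')$ is the probability that the two families have different first elements.

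\begin{fact}\label{fact:mono}
If $f\subseteq Y\sm V(\cA)$ is an edge, then $\Delta(\cA,Y\sm f)-\Delta(\cA,Y)\ge\dist_\cA(Y,Y\sm f)$.
\end{fact}

\begin{proof}
We have $\cC(\cA,Y\sm f)=\cC(\cA,Y)$ and $\cR(\cA,Y\sm f)\subseteq\cR(\cA,Y)$. If the smaller family is non-empty, use $\log a\ge1-1/a$. Otherwise the claim is clear.
\end{proof}

\subsection{The random reservoir}
Consider the following experiment.
\begin{enumerate}[label={\rm(E\arabic*)}]
\item Choose $T\subseteq U$ uniformly at random.
\item Independently, make each vertex a dial centre with probability $\gamma$, and each slot a switch centre with probability $100\gamma$, never both.
\item Choose an initial state $\sigma^0$. Each dial has $b=1$ if and only if its centre lies in $T$, and has a uniformly random $j$. Each switch is on with probability $1/2$.
\item Choose the petals of all objects one at a time. The order is given by independent uniform time stamps on the pairs in $U\times[m]$. Each petal is uniform among the petals at its centre which avoid all centres and all earlier petals, and which lie inside $T$ or outside $T$ according as it is present or absent in $\sigma^0$. Call the resulting reservoir $\cA$. If some choice is impossible, put $\cA:=\emptyset$.
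\item Independently of (E2)--(E4), run the greedy process on $T$. Obtain $T_t$ from $T$ by deleting those edges chosen by time $t$ which avoid $V(\cA)$.
\end{enumerate}
Note that $S_t\subseteq T_t=T_t[\sigma^0]$. For $0\le t\le1/\ell$ and $f\in J$, put
\[
\Phi(t):=\E\,\Delta(\cA,T_t),\qquad
w_f(t):=\E\bigl[1_{\{f\subseteq S_t\sm V(\cA)\}}\dist_\cA(T_t,T_t\sm f)\bigr],\qquad
w(t):=\max_fw_f(t).
\]

\begin{lemma}[Growth lemma]\label{lem:growth}
We have $\Phi'(t)\ge|U|w(t)/(M(k+1))$.
\end{lemma}

\begin{proof}
Each edge inside $S_t\sm V(\cA)$ is deleted from $T_t$ at rate $1/d$. So Fact~\ref{fact:mono} gives $\Phi'(t)\ge\sum_fw_f(t)/d$. The experiment is invariant under $\mathfrak G$, so $w_f(t)=w(t)$ for at least $|J|/M$ edges. Finally, $|J|=d|U|/(k+1)$.
\end{proof}

Fix $B,\rho,Q$ as in Lemma~\ref{lem:lattice}. For each $h\in B$ fix a list $\cP_h$ of $\lceil\gamma^{-k}\ell^2\rceil$ disjoint petals at $h$. Fix also $t\le1/\ell$. An \emph{outcome} records (E1)--(E4) and the greedy process up to time $t$.

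\begin{lemma}\label{lem:typical}
Wvhp the outcome has the following properties, in which case we call it \emph{typical}.
\begin{enumerate}[label={\rm(T\arabic*)}]
\item The set of centres is $O(\gamma)$-sparse, and every choice in {\rm(E4)} has at least $2^{-k-1}d$ options.
\item At every vertex, at least $2^{-k-1}d$ petals lie inside $T_t\sm V(\cA)$, and at least $2^{-k-1}d$ petals avoid $T\cup V(\cA)$.
\item For every $v\in V$ we have $|\Sigma_v|\ge90\gamma D$, $\sigma^0_v=|\Sigma_v|/2\pm\gamma D$ and $|\varphi(T)_v|\le\gamma D$. Moreover, at most $3\gamma D$ dial centres $u$ have $\varphi(u)_v\ne0$.
\item For every $h\in B$, some petal in $\cP_h$ consists of dial centres.
\item $\cR(\cA,T_t)\ne\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fact~\ref{fact:random}, wvhp the centres form an $O(\gamma)$-sparse set, and each of $T$ and $U\sm T$ contains $(2^{-k}-o(1))d$ petals at every vertex. Stop (E4) if fewer than $2^{-k-1}d$ options remain. By Lemma~\ref{lem:petals}, wvhp the petals chosen form an $O(\gamma)$-sparse set, so we do not stop. This gives (T1), and (T2) follows with Lemma~\ref{lem:nibble}. Property (T3) holds by Lemma~\ref{lem:freedman}, as $\varphi(U)=0$ and $D\ge1/\delta$. For each $h$, property (T4) fails with probability at most $\exp(-\ell^2)$.

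For (T5), continue the greedy process until the remaining set $S$ is $O(\gamma^{3k})$-sparse. Let $\Gamma'$ be the set of dial centres outside $T$. By Fact~\ref{fact:random}, wvhp $\Gamma'$ contains at least $(\gamma/3)^kd$ petals at every vertex. For each $u\in S$ in turn, choose a uniformly random petal at $u$ inside $\Gamma'$ which avoids the earlier ones. Stop if fewer than $(\gamma/3)^kd/2$ options remain. By Lemma~\ref{lem:petals}, wvhp the union $P$ of these petals is $O(\gamma^{2k})$-sparse, so we do not stop.

Thus $T\cup P$ has a perfect matching which contains all edges chosen by the greedy process. Hence $T_t\cup P$ is matchable. This set equals $T_t[\sigma]$, where $\sigma$ is obtained from $\sigma^0$ by making the centres in $P$ present.
\end{proof}

\subsection{The divisible states}
Fix a typical outcome. Let $\Gamma$ be the set of dial centres, and let $Y_0$ be $T_t$ with all controlled vertices removed. We regard the dial part $(b,j)$ of a state as a pair of vectors in $\Z^\Gamma\subseteq\Z^U$. Put
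\[
\cD:=\{(b,j):Y_0+b-j\in\Lambda+m\Z^U\}.
\]

\begin{lemma}\label{lem:coset}
A state $\sigma$ lies in $\cC(\cA,T_t)$ if and only if its dial part $(b,j)$ lies in $\cD$ and
\begin{equation}\label{eq:count}
\sigma_v=\varphi(Y_0+b-j)_v/m\qquad\text{for all }v\in V.
\end{equation}
For every $(b,j)\in\cD$, the right hand side is an integer between $0.4|\Sigma_v|$ and $0.6|\Sigma_v|$.
\end{lemma}

\begin{proof}
A petal at $u$ is congruent to $-u$ modulo $\Lambda$. So $T_t[\sigma]$ is congruent to $Y_0+b-j-m\sum s$, where $s$ ranges over the centres of the switches that are on. By Lemma~\ref{lem:lattice}(ii), a vector lies in $\Lambda$ if and only if it lies in $\Lambda+m\Z^U$ and in the kernel of $\varphi$. This proves the first assertion. Integrality holds because $\varphi(\Lambda+m\Z^U)\subseteq m\Z^V$.

For the initial state we have $\varphi(Y_0+b^0-j^0)_v-m\sigma_v^0=\varphi(T_t)_v=\varphi(T)_v$. Changing the state of one dial changes each coordinate of $\varphi(b-j)$ by at most $m$. So by (T3), the right hand side of~\eqref{eq:count} is $|\Sigma_v|/2\pm5\gamma D$.
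\end{proof}

\section{The cost of a move}\label{sec:cost}

A \emph{move} is a triple $(\cU,\sigma,\sigma')$, where $\cU$ is a reservoir with $O(1)$ objects, $\sigma$ and $\sigma'$ are states of $\cU$, and $\emptyset[\sigma']-\emptyset[\sigma]$ is the boundary of a short word. The constants in this definition are those that arise in Section~\ref{sec:iso}, and they depend only on $k$ and $M$.

Suppose that the outcome is typical and $\cU\subseteq\cA$. Choose a state from $\cR(\cA,T_t)$ with probability proportional to its weight. Let $\fail(\cU,\sigma,\sigma')$ be the probability that it agrees with $\sigma$ on $\cU$, and that replacing $\sigma$ by $\sigma'$ takes it out of $\cR(\cA,T_t)$. For all other outcomes put $\fail(\cU,\sigma,\sigma'):=0$.

For an object $o$ with $a$ petals put $\alpha(o):=\gamma d^{-a}$, and put $\alpha(\cU):=\prod_{o\in\cU}\alpha(o)$. The dials with a given centre have total $\alpha$-value at most $\gamma$, and so do the switches. The objects containing a given vertex have total $\alpha$-value $O(\gamma)$.

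\begin{lemma}[Move lemma]\label{lem:move}
For every move, $\E\fail(\cU,\sigma,\sigma')=O(\alpha(\cU)w(t))$.
\end{lemma}

\begin{proof}
Fix a short word $z$ with $\partial z=\emptyset[\sigma']-\emptyset[\sigma]$. Let $Z$ be the union of $V(\cU)$ and the edges of $z$, so $|Z|=O(1)$. Consider a typical outcome $\omega$ with $\cU\subseteq\cA$.

\medskip\noindent\emph{Step 1: Releasing the objects that meet $Z$.}
Let $\cU'\supseteq\cU$ consist of the objects of $\cA$ which meet $Z$, and put $\cA^\circ:=\cA\sm\cU'$. There are $O(1)$ states $\sigma''$ of $\cU'$ extending $\sigma$. For each of them let $Y:=T_t[\sigma'']$ and $Y':=Y+\partial z$. Note that $Y'$ is a set.

The members of $\cR(\cA,T_t)$ extending $\sigma''$ correspond to the members of $\cR(\cA^\circ,Y)$. The move fails precisely for those outside $\cR(\cA^\circ,Y')$. By Lemma~\ref{lem:coset}, between $40\%$ and $60\%$ of the switches in each class are on in these states. So removing $O(1)$ switches changes their weights by a factor $\Theta(1)$. It follows that
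\begin{equation}\label{eq:release}
\fail(\cU,\sigma,\sigma')
\le O(1)\sum_{\sigma''}\frac{W_{\cA^\circ}(\cR(\cA^\circ,Y)\sm\cR(\cA^\circ,Y'))}{W_{\cA^\circ}(\cR(\cA^\circ,Y))}
\le O(1)\sum_{\sigma''}\dist_{\cA^\circ}(Y,Y').
\end{equation}

\medskip\noindent\emph{Step 2: A path from $Y$ to $Y'$.}
Let $a:=\|z\|_1$. For each $u\in Z$ and each integer $-a\le i\le a+1$ we choose a petal $A_{u,i}$ at $u$, called a \emph{buffer}. The buffers are to be disjoint from each other and from $Z\cup V(\cA)$. Moreover, $A_{u,i}$ is to lie inside $Y$ if $i>0$ and outside $Y$ if $i\le0$. We choose them one at a time, uniformly at random. By (T2), any given list of buffers has probability $O(d^{-g})$, where $g=O(1)$ is the number of buffers.

We represent an integer $y\in[-a,a+1]$ at $u$ in either of two ways:
\begin{itemize}
\item $u$ is absent, and $A_{u,i}$ is present if and only if $i>y$;
\item $u$ is present, and $A_{u,i}$ is present if and only if $i\ge y$.
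\end{itemize}
These differ by the edge $\{u\}\cup A_{u,y}$. Initially, $Y$ represents its own indicator value at each $u\in Z$.

We now apply the edges of $z$ one at a time. To add an edge, first change representations so that all its vertices are absent. Adding it then increases the represented values on the edge by one. Subtracting an edge is the reverse operation. At the end the represented values are those of $Y'$. After making $u$ present exactly when its value is $1$, all buffers are restored and we have reached $Y'$.

So $Y$ and $Y'$ are joined by a path of $O(1)$ steps. Each step is between two sets $Y_1$ and $Y_1\sm f$, where $f\subseteq Y_1$ is an edge of $z$ or the edge of a buffer. By the triangle inequality, \eqref{eq:release} is bounded by $O(1)$ times the sum of the terms $\dist_{\cA^\circ}(Y_1,Y_1\sm f)$, averaged over the buffers.

There are at most $d^g$ lists of buffers. We may therefore fix the list, the position of the step in the path and the edge $f$. It remains to show that the corresponding term, summed over $\sigma''$, has expectation $O(\alpha(\cU)w_f(t))$.

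\medskip\noindent\emph{Step 3: Comparing outcomes.}
Let $Z^*$ be the union of $Z$, $V(\cU')$ and the buffers. Let $L$ be the set of edges meeting $Z^*$ which the greedy process has chosen by time $t$. Let $Z^{**}$ be the union of $Z^*$ and the edges in $L$. These edges are disjoint, so $|Z^{**}|=O(1)$. We define a new outcome $\omega^\circ$ from $(\omega,\sigma'')$ as follows:
\begin{itemize}
\item discard the objects in $\cU'$, so that their centres are no longer centres;
\item discard the edges in $L$ from the greedy process;
\item change $T$ on $Z^{**}$ so that it agrees there with $Y_1$.
\end{itemize}
The set $T$ is unchanged on $V(\cA^\circ)$ and on the remaining chosen edges, so $\omega^\circ$ is a possible outcome. Its reservoir is $\cA^\circ$, and its set $T_t$ is $Y_1$. No chosen edge meets $Z^*$, so in $\omega^\circ$ we have $f\subseteq S_t\sm V(\cA^\circ)$. Hence our term is the value at $\omega^\circ$ of the random variable whose expectation is $w_f(t)$.

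We compare the probability densities $P(\omega)$ and $P(\omega^\circ)$. The choice in (E1) is uniform. By (T1), each discarded object $o$ contributes a factor $O(\alpha(o))$ to $P(\omega)/P(\omega^\circ)$. For a remaining petal with centre $h$, the number of options in (E4) changes by at most $d\sum_{v\in Z^{**}}x(h,v)$. By (T1), these relative changes add up to $O(\gamma)$ over all petals, so together they contribute a factor $1+o(1)$.

Given $T$, a run of the greedy process with $n'$ chosen edges has density
\[
d^{-n'}\exp\Bigl(-\int_0^t|J[S_s]|/d\;\mathrm ds\Bigr).
\]
At all times, the sets $S_s$ of the two outcomes differ only within $Z^{**}$. So the integrals differ by $O(1)$. Altogether,
\[
P(\omega)\le O(1)\,\alpha(\cU')\,d^{-|L|}P(\omega^\circ).
\]

Given $\omega^\circ$, the pair $(\omega,\sigma'')$ is determined by $\cU'$, by $L$ and the times of its edges, and by $O(1)$ further bits. Every object in $\cU'\sm\cU$ meets the fixed set $Z$, so the possible values of $\alpha(\cU')$ sum to $O(\alpha(\cU))$. Every edge in $L$ meets $Z^*$, so summing $d^{-|L|}$ over $L$ and integrating over the times gives $O(1)$. Thus the preimages of $\omega^\circ$ have total density $O(\alpha(\cU))P(\omega^\circ)$. Integrating over $\omega^\circ$ completes the proof.
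\end{proof}

\section{An isoperimetric inequality}\label{sec:iso}

\begin{lemma}[Isoperimetric lemma]\label{lem:iso}
There is a negligible $\varepsilon_0$ such that $\Phi(t)\le O(\ell^{-3}|U|w(t))+\varepsilon_0$ for all $0\le t\le1/\ell$.
\end{lemma}

\begin{proof}
Since $\Delta\le|U|^2$, outcomes which are not typical contribute negligibly to $\Phi(t)$. Consider a typical outcome, and write $\cC$, $\cR$ and $\Delta$ for the values at $(\cA,T_t)$.

\medskip\noindent\emph{Step 1: Product coordinates for $\cC$.}
For $h\in B$, let $P_h$ be the first petal in $\cP_h$ which consists of dial centres. Let $\pi\colon\Z^U\to\Z^\Gamma$ be $\rho$ followed by the linear map $h\mapsto-P_h$. For each $u\in U$, the vector $u-\pi(u)$ is the boundary of a short word. Hence so is $\pi(f)$ for each edge $f$.

Modulo $m$, the group $\Z^\Gamma\cap(\Lambda+m\Z^U)$ is generated by the vectors $u-\pi(u)$ with $u\in\Gamma$ and $\pi(f)$ with $f\in Q$. Indeed, if $j$ lies in this group, write $j=(j-\pi(j))+\pi(j)$ and apply Lemma~\ref{lem:lattice}(iii) to the second term.

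Consider the product space
\[
\Omega:=\{0,1\}^\Gamma\times\Z_m^\Gamma\times\Z_m^Q\times[0,1]^{\Sigma},\qquad\text{where }\Sigma:=\bigcup_v\Sigma_v,
\]
with uniform measure $\mu$. Write its points as $(b,(a_u),(a_f),(\xi_s))$, and call $\xi_s$ the \emph{label} of the switch $s$. We map such a point to the state with bits $b$ and
\[
j\equiv\pi(Y_0+b)+\sum_{u\in\Gamma}a_u(u-\pi(u))+\sum_{f\in Q}a_f\pi(f)\pmod m.
\]
In each $\Sigma_v$ we turn on the switches with the smallest labels, their number being given by~\eqref{eq:count}.

The pair $(b,j)$ is uniform on $\cD$. Given $(b,j)$, the switches that are on form uniformly random subsets of the required sizes. So by Lemma~\ref{lem:coset}, the image of $\mu$ is the distribution on $\cC$ proportional to $W_\cA$. Let $A\subseteq\Omega$ be the preimage of $\cR$. By (T5) we have $\mu(A)>0$ and $\Delta=\log(1/\mu(A))$. Lemma~\ref{lem:tensor} gives
\begin{equation}\label{eq:tensor}
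\Delta\le\sum_i\E_y\log(1/p_i(y)),
\end{equation}
where $y$ is uniform in $A$. The image of $y$ is distributed as in the definition of $\fail$. Conditional on this image, the labels in each class are uniform subject to the switches that are on having the smallest labels.

\medskip\noindent\emph{Step 2: The discrete coordinates.}
Let $i$ be one of the coordinates $b_u$, $a_u$ or $a_f$. It has at most $m$ values. So $\log(1/p_i(y))$ is at most $\log m$, and is zero unless some change of this coordinate takes $y$ out of $A$.

Let $B_i\subseteq B$ be the support of $\rho(u)$ or $\rho(f)$, as appropriate, so $|B_i|\le k(k+1)$. Let $\Gamma_i$ be the union of the $P_h$ with $h\in B_i$, together with $u$ in the first two cases. A change of coordinate $i$ affects only the dials with centres in $\Gamma_i$. By~\eqref{eq:count}, it also toggles $O(1)$ switches, all in classes where $\varphi$ is non-zero on some vertex of $\Gamma_i$.

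We claim that these dials and switches, with their old and new states, form a move. Each petal is an edge minus its centre. So the change in the set $T_t[\sigma]$ is the boundary of a short word plus a vector $y'$ supported on centres, with $\|y'\|_1=O(1)$. Modulo $m$, the vector $y'$ is a multiple of $u-\pi(u)$ or $\pi(f)$. So $y'$ is the boundary of a short word plus $my''$, where $\|y''\|_1=O(1)$. Both states lie in $\cC$, so $\varphi(y'')=0$. The claim follows from Lemma~\ref{lem:lattice}(ii).

Condition on the image of $y$ and on the amount by which the coordinate is changed. In each class, the toggled switches form a uniformly random subset of those that are on, or of those that are off. By (T3) and Lemma~\ref{lem:coset}, any given set of $g$ switches is therefore the toggled set with probability $O((\gamma D)^{-g})$. Hence the $i$th term of~\eqref{eq:tensor} is at most
\[
O(1)\sum(\gamma D)^{-g}\fail(\cU,\sigma,\sigma').
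\]
Here the sum is over all moves consisting of one dial at each vertex of $\Gamma_i$ and $g=O(1)$ switches in the classes described above.

We now take the expectation over the outcome. To do so, we sum over all possible choices of the $P_h\in\cP_h$ for $h\in B_i$, and apply Lemma~\ref{lem:move} to each move. The switches in one class have total $\alpha$-value at most $\gamma D$, which cancels the factor $(\gamma D)^{-1}$. The dials contribute $\gamma^{|\Gamma_i|}$. So the expectation is $O(w(t))\sum\gamma^{|\Gamma_i|}$, where the sum is over the choices of the $P_h$.

Choose the $P_h$ one at a time. Only $O(1)$ members of $\cP_h$ meet $u$ or an earlier choice, and each of the others contributes a factor $\gamma^k$. Each $h$ thus contributes $|\cP_h|\gamma^k+O(1)=O(\ell^2)$. The vertex $u$, where relevant, contributes a further factor $\gamma$. Summing over $u\in U$ and $f\in Q$, the discrete coordinates contribute
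\[
O\bigl((\gamma|U|+|Q|)\ell^{2k(k+1)}w(t)\bigr)=O(\ell^{-3}|U|w(t))
\]
to $\Phi(t)$.

\medskip\noindent\emph{Step 3: The labels.}
Let $s\in\Sigma_v$, and let $\xi'<\xi''$ be the $\sigma_v$th and $(\sigma_v+1)$st smallest labels in $\Sigma_v$. As $\xi_s$ varies, only two states occur. The current one occurs on an interval of length $\xi''$ or $1-\xi'$. In the other, $s$ has exchanged its state with one switch $s'\in\Sigma_v$. This exchange is a move, by Lemma~\ref{lem:lattice}(ii).

Conditional on the image of $y$, the switch $s'$ is uniform among those in the state opposite to that of $s$, and is independent of $\xi'$ and $\xi''$. These two labels are order statistics of uniform variables, and $\sigma_v=(0.5\pm0.1)|\Sigma_v|$. So $\log(1/\xi'')$ and $\log(1/(1-\xi'))$ have conditional expectation $O(1)$.

Hence the term of~\eqref{eq:tensor} belonging to $s$ is $O(1/(\gamma D))$ times the sum of $\fail$ over all exchanges of $s$ with a switch in its class. By Lemma~\ref{lem:move}, the labels contribute $O(N(\gamma D)^2(\gamma D)^{-1}w(t))=O(\gamma|U|w(t))$ to $\Phi(t)$. This completes the proof.
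\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The factorisation theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:growth} and~\ref{lem:iso}, there is a constant $c>0$ such that
\[
\Phi'(t)\ge c\ell^3(\Phi(t)-\varepsilon_0)\qquad\text{for }0\le t\le1/\ell.
\]
Since $\Phi(1/\ell)\le|U|^2$, we obtain
\[
\Phi(0)\le\varepsilon_0+e^{-c\ell^2}|U|^2=o(1).
\]
So with probability $1-o(1)$ we have $\Delta(\cA,T)<\log2$.

Obtain $\bar\cA$ from $\cA$ by reversing the sequence of petals of every dial. For a state $\sigma$ of $\cA$, define a state $\bar\sigma$ of $\bar\cA$ by replacing each $(b,j)$ by $(1-b,m-1-j)$ and toggling every switch. Then
\[
(U\sm T)[\bar\sigma]=U\sm T[\sigma]\qquad\text{and}\qquad W_{\bar\cA}(\bar\sigma)=W_\cA(\sigma).
\]
The steps (E1)--(E4) are symmetric under this operation, so $(\bar\cA,U\sm T)$ has the same distribution as $(\cA,T)$. Hence there is an outcome in which both $\Delta(\cA,T)$ and $\Delta(\bar\cA,U\sm T)$ are less than $\log2$.

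By Lemma~\ref{lem:lattice}(i), the map $\sigma\mapsto\bar\sigma$ is a weight-preserving bijection from $\cC(\cA,T)$ to $\cC(\bar\cA,U\sm T)$. On each side, the matchable states carry more than half of the weight. So there is a state $\sigma$ for which both $T[\sigma]$ and its complement are matchable. Thus $J$ has a perfect matching, and $H$ can be partitioned into $\lambda(H)$-factors.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:hosts} and Corollaries~\ref{cor:F} and~\ref{cor:geom}}
We use the fact that the inclusion matrix of $r$-subsets against $f$-subsets of an $(f+r)$-set is invertible over $\mathbb Q$~\cite{Go}. The same holds for subspaces of $\mathbb F_q^{f+r}$~\cite{Ka}.

\begin{proof}[Proof of Theorem~\ref{thm:hosts}]
The hypergraph $H$ is $|F|$-uniform with $|F|\ge2$, and it is regular by edge-transitivity of $G$. Each $f$-vertex clique carries at most $f!$ copies of $F$, and every orbit of copies is represented in every such clique. So $H$ is $f!$-symmetric.

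Every edge $e$ of $G$ lies in a clique on $f+r$ vertices. So a bounded non-zero multiple of $e$ is a bounded integer combination of $f$-vertex cliques. The sum of all copies of $F$ in such a clique is a non-zero multiple of the clique. Hence $H$ is $M$-decodable for some $M=M(F)$.

Let $K$ be a largest clique of $G$. Choose a uniformly random image of $K$ under $\Aut(G)$, a random $f$-subset of it, and a random $r$-subset $e$ of that. This gives a uniformly random pair consisting of an $f$-vertex clique and one of its edges. Conditional on $e$, the clique contains a given vertex outside $e$ with probability at most $f/(|V(K)|-r)$. All such pairs support the same number of copies of $F$ through $e$. So the codegrees of $H$ are at most $f/(|V(K)|-r)$ times its degree. Theorem~\ref{thm:main} now applies with $C':=C+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:F}]
Apply Theorem~\ref{thm:hosts} with $G=K_n^{(r)}$. Wilson~\cite{W99} proved that for $n\ge f+r$, there is an integer combination of copies of $F$ covering every $r$-set exactly $\lambda$ times if and only if $K_n^{(r)}$ is $(F,\lambda)$-divisible. (For cliques this is due to Graver and Jurkat~\cite{GJ} and to Wilson~\cite{W73}.) So $\lambda(H)=\lambda_0$.
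\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geom}]
The relevant classical group is transitive on the members of $X$ of each dimension, by Witt's theorem in the polar case. So $H$ is regular and edge-transitive. Every $r$-dimensional member of $X$ lies in an $(f+r)$-dimensional one, so $H$ is $M$-decodable for some $M=M(q,f,r)$.

An $r$-dimensional member lies in at least $q^{n-r-1}$ members of dimension $r+1$. Each of these lies in the same number of $f$-dimensional members, and an $f$-space contains at most $q^f$ of them. So the codegrees of $H$ are at most $q^{f+r+1-n}$ times its degree. The logarithm of the number of vertices of $H$ is at most a constant multiple of $n$, so Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
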